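\documentclass[12pt]{article}

\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}

\def\QQ{\mathbb{Q}}
\def\ZZ{\mathbb{Z}}
\def\Qp{\mathbb{Q}_p}
\def\Zp{\mathbb{Z}_p}
\def\Cp{\mathbb{C}_p}
\def\eps{\varepsilon}
\def\OO{\mathcal{O}}
\def\at{\widetilde{\mathbf{A}}}
\def\bt{\widetilde{\mathbf{B}}}
\def\et{\widetilde{\mathbf{E}}}
\def\BdR{\mathbf{B}_{\mathrm{dR}}}
\def\D{\mathbf{D}}
\def\DdR{\mathbf{D}_{\mathrm{dR}}}
\def\HH{\mathbf{H}}
\def\calE{\mathcal{E}}
\def\F{\mathcal{F}}
\def\calS{\mathcal{S}}
\def\U{\mathcal{U}}
\def\m{(\varphi,\Gamma)}
\def\Gal{\mathrm{Gal}}
\def\Fil{\mathrm{Fil}}
\def\SL{\mathrm{SL}}
\def\GL{\mathrm{GL}}
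\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title{Reciprocity and Selmer Ranks for de Rham Representations in the Cyclotomic Tower}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove an asymptotic reciprocity law for every de Rham representation of
$G_{\Qp}$: once Iwasawa cohomology is identified with the $\m$-module, the
Bloch-Kato subspaces at highly ramified characters tend to a step of the
Hodge-Tate filtration. We deduce an exact formula for the ranks of Bloch-Kato
Selmer groups in the cyclotomic tower of a number field when the local
monodromy is large. The representation need not be ordinary, crystalline or
trianguline. For even symmetric powers of modular forms with large local
monodromy, we obtain the dimension predicted by Bloch and Kato for all but
finitely many cyclotomic twists.
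\end{abstract}

\tableofcontents

\section*{Introduction}

For an ordinary $p$-adic representation, the ranks of the Selmer groups in the
cyclotomic tower are governed by a single module over the Iwasawa algebra. This
goes back to Mazur \cite{Ma72} and Greenberg \cite{Gr89}. It holds because the
Bloch-Kato local condition \cite{BK90} is then cut out by a subrepresentation,
and so varies algebraically with the character. For a general de Rham
representation it does not vary algebraically. In this paper we find its
limiting behavior, and use it to compute Selmer ranks.

We now state the results, leaving some definitions to later sections. Let $p$
be any prime. Representations have coefficients in a finite extension
$L\subset\Cp$ of $\Qp$, and the cyclotomic character has Hodge-Tate weight $1$.
Let $\QQ_\infty$ be the cyclotomic $\Zp$-extension of $\QQ$, let $\Lambda$ be
its Iwasawa algebra with $p$ inverted, and write $\HH^i$ for Iwasawa
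cohomology. ``Almost all'' means all but finitely many.

With Selmer groups of de Rham representations in view, Liu \cite{Li07} proved
the Euler-Poincar\'e formula and Tate duality for $\m$-modules over the Robba
ring. Pottharst \cite{Pot13} then replaced Greenberg's subrepresentations by
$\m$-submodules. But a de Rham representation may have no proper saturated
submodule at all. What it always has is a Hodge-Tate decomposition. We let
$\F\subset\Cp\otimes_LV$ be the sum of the pieces of weight $\geq1$. For almost
all characters $\chi$, it has the same dimension as $H^1_f(\Qp,V\otimes\chi)$.

To compare these two spaces we use an isomorphism
\[
\mu:\calE\otimes_\Lambda\HH^1(\Qp,V)\cong\D(V)
\]
with Fontaine's $\m$-module, which comes from work of Colmez \cite{Co10}. Let
$\calS$ be the ring of bounded sequences in $\Cp$ modulo null sequences.
Evaluation at $p^n$-th roots of unity, for growing $n$, defines a map
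$\Theta:\D(V)\to\calS\otimes_LV$. Finally, let
$E_n(x)\in(\Cp\otimes_LV)/\F$ be the dual exponential of $x$ at a standard
character $\chi_n$ of order $p^n$, normalized by explicit nonzero constants.

\begin{theorem}\label{A}
Let $V$ be a de Rham representation of $G_{\Qp}$. For every
$x\in\HH^1(\Qp,V)$, the sequence $(E_n(x))_n$ is bounded, and
\[
(E_n(x))_n=\Theta(\mu(x))\bmod\F .
\]
\end{theorem}

Now let $F$ be a number field, and let $V$ be a representation of $G_F$ which
is de Rham above $p$ and unramified outside a finite set $S$ containing the
places above $p$ and $\infty$. For each $v\mid p$, choose
$G_{F_v}$-subrepresentations $V_v^+\subset V_v^{++}\subset V$ such that the
weights of $V_v^+$ are $\geq1$ and those of $V/V_v^{++}$ are $\leq0$. The
choice $V_v^+=0$, $V_v^{++}=V$ is always allowed. Put
\[
M_v=V_v^{++}/V_v^+,\qquad c_v=\dim_L\Fil^0\DdR(M_v).
\]
For a set $\Sigma$ of places above $p$, let $s_\Sigma$ be the $\Lambda$-rank
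of the Greenberg Selmer module
\[
Z_\Sigma=\ker\Big(\HH^1(G_{F,S},V)\to
\bigoplus_{v\in\Sigma}\HH^1(F_v,V/V_v^{++})\oplus
\bigoplus_{v\mid p,\ v\notin\Sigma}\HH^1(F_v,V/V_v^{+})\Big).
\]
The representation $M=\bigoplus_{v\mid p}\Ind_{F_v}^{\Qp}M_v$ of $G_{\Qp}$ is
a direct sum of subspaces $M_\tau$, indexed by the embeddings
$\tau:F\to\overline{\QQ}_p$. We say that the local monodromy is \emph{large}
if the following two conditions hold.
\begin{enumerate}
\item[(L1)] For each $\tau$ with $M_\tau\neq0$, the Zariski closure over
$\overline{L}$ of the image of $G_{\Qp}$ in $\GL(M)$ contains a homomorphic
image of $\SL_2$ which acts irreducibly on $M_\tau$ and trivially on the other
summands.
\item[(L2)] If $M_v\neq0$, then $F_v\otimes_{\Qp}L(\mu_{p^\infty})$ is a field.
\end{enumerate}
Condition (L2) holds if $p$ splits completely in $F$, and also if $L=\Qp$ and
$p$ is unramified in $F$. For $F=\QQ$, condition (L1) holds if the closure
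contains $\SL(M)$, $\mathrm{Sp}(M)$, an odd $\mathrm{SO}(M)$, or $\SL_2$ acting
by a symmetric power. Our main result is the following.

\begin{theorem}\label{B}
Suppose the local monodromy is large. Then for almost all characters $\chi$ of
$\Gal(\QQ_\infty/\QQ)$ of finite order,
\[
\dim H^1_f(F,V\otimes\chi)=\max_\Sigma\Big(s_\Sigma-\sum_{v\in\Sigma}c_v\Big).
\]
\end{theorem}

When all $M_v$ vanish, this is the classical statement for ordinary
representations. At the other extreme, when $F=\QQ$ and $M=V$, the right side
involves only the ranks that appear in the weak Leopoldt conjecture
\cite{PR95}. These are known in many cases. Write $d^-$ for the dimension of
the $(-1)$-eigenspace of complex conjugation.

\begin{theorem}\label{C}
Let $V$ be a finitely ramified representation of $G_\QQ$ which is de Rham at
$p$. Suppose the Zariski closure over $\overline{L}$ of the image of $G_{\Qp}$
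contains a homomorphic image of $\SL_2$ acting irreducibly on $V$. Assume one
of the following:
\begin{enumerate}
\item[(a)] $V$ and $V^\vee(1)$ satisfy the weak Leopoldt conjecture over
$\QQ(\mu_{p^\infty})$;
\item[(b)] the semisimplified reduction of $V$ has abelian image;
\item[(c)] $V=\Sym^{2j}V_f$, where $j\geq1$ and $f$ is a newform of weight
$\geq2$.
\end{enumerate}
Then for almost all pairs $(k,\chi)$, with $k\in\ZZ$ and $\chi$ a Dirichlet
character of $p$-power conductor, the twist $W=V(k)\otimes\chi$ satisfies
\[
\dim H^1_f(\QQ,W)=\max\big(0,\ d^-(W)-\dim\Fil^0\DdR(W)\big).
\]
\end{theorem}

This is the least value that global duality allows. In case (c) it is the value
predicted by Bloch and Kato. Case (b) assumes no automorphy and includes
central twists. For example, it applies to every symmetric power of the
representation of Ramanujan's form of weight $12$, for $p=2,3,5,7$.

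The proof of Theorem \ref{A} starts from the reciprocity law of Cherbonnier and
Colmez \cite{CC99} and localizes a Gauss sum at its critical point. This device
is classical (see \cite{DH81}), and Rodrigues Jacinto \cite{RJ18} used related
sums to interpolate exponentials of de Rham $\m$-modules at highly ramified
characters. To pass to Theorem \ref{B}, we observe that the values of $\Theta$
are linearly disjoint from $\Cp$. Thus the local Galois group can move $\F$
while fixing every Iwasawa cohomology class, and this forces $\F$ into general
position.

Earlier bounds for Selmer ranks at non-ordinary primes use either Euler
systems, as in Kato's work \cite{Ka04}, or explicit matrices attached to
crystalline representations \cite{Ko03, Pol03, Sp13, LLZ17, LP20}. The closest
general local result is the determination of universal norms by Perrin-Riou
\cite{PR00} and Berger \cite{Be05}. It concerns one class that satisfies the
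local condition in every layer, whereas we need families of classes and
arbitrary infinite sets of characters. We should also say what is not proved
here. We do not compute the ranks $s_\Sigma$ in general. Moreover (L1) fails
for elliptic curves over $\QQ$ with good reduction and $a_p=0$, where there is
a real local obstruction (Remark \ref{sharp}).

\section{Preliminaries}

\subsection{Overconvergence and the operator $\psi$}

The facts collected here are from \cite{CC98}, \cite{Be02}, \cite[\S5]{Co08}
and \cite{Co10}.

Let $\OO$ be the ring of integers of $L$. Fix a compatible system
$\eps=(\eps^{(n)})$ of primitive $p^n$-th roots of unity, and put
$K_n=\Qp(\eps^{(n)})$ and $H=\Gal(\overline{\QQ}_p/\bigcup K_n)$. We identify
$\Gamma=G_{\Qp}/H$ with $\Zp^\times$, writing $\sigma_a$ for the element
corresponding to $a$. Let $\et$ be the tilt of $\Cp$, with valuation $v$, and
choose $\varpi\in\et$ with $v(\varpi)=1$. Put $\at=W(\et)$,
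$\at^+=W(\et^+)$, $\bt=\at[1/p]$, $\pi=[\eps]-1$ and $t=\log[\eps]$.

Let $V$ be a representation of $G_{\Qp}$ with a stable lattice $T$. Fontaine's
module $\D(T)$ is contained in $(\at\otimes_{\Zp}T)^H$, and $\D(V)=\D(T)[1/p]$
is a vector space of dimension $\dim V$ over the field
$\calE=\OO((\pi))^\wedge[1/p]$. The weak topology of $\D(T)$ is induced by the
open subgroups
\[
U_{m,k}=(p^m\at+[\varpi]^k\at^+)\otimes T .
\]
These are $\at^+$-modules, and $\varphi(U_{m,k})=U_{m,pk}$. Let $\psi$ be the
usual left inverse of $\varphi$. For $z\in\D(V)$ we have
\begin{equation}\label{decomp}
z=\sum_{0\leq a<p^j}[\eps]^a\varphi^j(z_{a,j}),\qquad
z_{a,j}=\psi^j([\eps]^{-a}z).
\end{equation}

For $z=\sum_{k\geq0}p^k[z_k]\in\at$ and $i\geq0$, put
\[
w_i(z)=\inf_k\big(k/2+p^{-i}v(z_k)\big).
\]
The element $z$ is overconvergent if and only if $w_i(z)>-\infty$ for some $i$.
We extend $w_i$ to $\at\otimes T$ by means of a $\Zp$-basis of $T$. We will use
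the following properties.
\begin{enumerate}
\item[(1)] We have $w_i(z+z')\geq\min(w_i(z),w_i(z'))$,
$w_i(zz')\geq w_i(z)+w_i(z')$ and $w_{i+1}\circ\varphi=w_i$. For $A\geq0$, the
set $\{w_i\geq-A\}$ is a weakly closed subgroup containing $\at^+$.
\item[(2)] If $w_c(z)\geq-A$, then $w_i(z)\geq-Ap^{c-i}$ for $i\geq c$.
\item[(3)] If $w_i(z)>-\infty$, the series for $\varphi^{-i}(z)$ converges in
$\BdR^+$ to an element $\iota_i(z)$. The map $\iota_i$ is a Galois equivariant
ring homomorphism, and $\iota_i([\eps])=\eps^{(i)}e^{t/p^i}$. It sends
$\{w_i\geq-A\}$ to a bounded subset of each $\BdR^+/t^h$.
\item[(4)] Let $\theta_i(z)\in\Cp$ be the reduction of $\iota_i(z)$ modulo $t$.
If $z\in p^m\at$, then $v_p(\theta_i(z))\geq w_i(z)+m/2$.
\end{enumerate}

Suppose $V$ is de Rham. Choose an $L$-basis $e_1,\dots,e_d$ of $\DdR(V)$ adapted
to the filtration, with $e_i$ in degree $h_i$. The elements $t^{-h_i}e_i$ form a
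basis of $\BdR^+\otimes_{\Qp}V$ over $\BdR^+\otimes_{\Qp}L$. Their images $f_i$
form a basis of $\Cp\otimes_LV$, and $\F$ is spanned by the $f_i$ with $h_i<0$.

\begin{lemma}\label{sharpmod}
There is a compact $\OO[[\pi]]$-submodule $D^\sharp$ of $\D(T)$, stable under
$\psi$ and $\Gamma$ and containing $\D(T)^{\psi=1}$, on which $w_c$ is bounded
below for some $c\geq1$. If $V$ is de Rham, we can choose $c$ so that for all
$z\in D^\sharp$,
\[
\iota_c(z)=\sum_{i=1}^d\sum_{k\geq0}z^{(i,k)}t^{k-h_i}e_i,\qquad
z^{(i,k)}\in K_c\otimes_{\Qp}L,
\]
and each function $z\mapsto z^{(i,k)}$ is bounded on $D^\sharp$.
\end{lemma}
\begin{proof}
Take Colmez's module $D^\sharp$. It is compact, is stable under $\psi$ and
$\Gamma$, contains $\D(T)^{\psi=1}$, and consists of overconvergent elements
\cite[\S\S II.4, II.5, II.7]{Co10}. So it is the increasing union of its closed
subgroups $\{w_c\geq-c\}$. By Baire's theorem one of these is open, hence of
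finite index, and then a later one is all of $D^\sharp$. If $V$ is de Rham and
$c$ is large, then $\iota_c(D^\sharp)\subset K_c((t))\otimes\DdR(V)$ by
\cite[Proposition 5.7]{Be02}. The remaining claims follow from (3).
\end{proof}

\subsection{Iwasawa cohomology and Bloch-Kato groups}\label{iw}

Let $\triangle$ be the torsion subgroup of $\Gamma$. Put $\nu=1$ if $p$ is odd
and $\nu=2$ if $p=2$. Then
\[
\ell(a)=p^{-\nu}\log a
\]
is an isomorphism from $\Gamma/\triangle=\Gal(\QQ_\infty/\QQ)$ to $\Zp$. We
embed the principal ideal domain $\Lambda=\OO[[\Gamma/\triangle]][1/p]$ in
$\calE$ by $\sigma_a\mapsto[\eps]^{\ell(a)}$. We define the standard character
of order $p^n$ by
\[
\chi_n(a)=(\eps^{(n)})^{\ell(a)}.
\]
For $n\geq1$ its conductor is $p^{n+\nu}$.

Let $G$ be $G_{F,S}$, or $G_{F_v}$ for a finite place $v$. For a representation
$V$ of $G$, put $\HH^i(G,V)=H^i(G,T\otimes\OO[[\Gamma/\triangle]])[1/p]$, where
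$G$ acts on the second factor by the inverse of the tautological character.
This is a finitely generated $\Lambda$-module \cite{Ne06}. For a continuous
character $\chi:\Gamma/\triangle\to\overline{\QQ}_p^\times$, put
$V_\chi=V\otimes\chi^{-1}$. We extend scalars to $\Cp$ in the cohomology of
$V_\chi$. There is an injective specialization map
\[
\HH^1(G,V)\otimes_{\Lambda,\chi}\Cp\to H^1(G,V_\chi),
\]
which is bijective for almost all $\chi$. Likewise, the kernel of a map of
finitely generated $\Lambda$-modules commutes with specialization at almost all
$\chi$.

The image of $G_{F_v}$ in $\Gamma/\triangle$ is open. Hence
$H^0(F_v,V_\chi)=0$ for almost all $\chi$, and by local duality the same holds
for $H^2$. For such $\chi$, the Euler-Poincar\'e formula shows that
$H^1(F_v,V_\chi)$ is zero if $v\nmid p$, and has dimension
$[F_v:\Qp]\dim V$ if $v\mid p$.

If $K/\Qp$ is finite and $V$ is a de Rham representation of $G_K$, then
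\begin{equation}\label{dimf}
\dim H^1_f(K,V)=\dim\DdR(V)/\Fil^0+\dim H^0(K,V).
\end{equation}
Moreover $H^1_f$ is contained in $H^1_g$, which is the kernel of the dual
exponential $\exp^*:H^1(K,V)\to\Fil^0\DdR(V)$. Both subspaces are functorial
and compatible with Shapiro's lemma \cite{BK90, Ka93}.

The next theorem is due to Fontaine and to Cherbonnier and Colmez
\cite[II.1, IV.2]{CC99}; see also \cite[Theorem II.6]{Be03}.

\begin{theorem}\label{CC}
For a representation $V$ of $G_{\Qp}$, there is a functorial isomorphism of
$\OO[[\Gamma]]$-modules $\D(T)^{\psi=1}\cong\varprojlim H^1(K_N,T)$, written
$x\mapsto(x_N)$. If $V$ is de Rham and $N$ is large, then $p^N\exp^*(x_N)$ is
the coefficient of $t^0$ in $\iota_N(x)\in K_N((t))\otimes\DdR(V)$.
\end{theorem}

In particular, $\HH^1(\Qp,V)$ is the space of $\triangle$-coinvariants of
$\D(V)^{\psi=1}$.

\section{An asymptotic reciprocity law}

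\subsection{Direct image by the logarithm}

Let $V$ be a representation of $G_{\Qp}$. For $x\in\D(V)^{\psi=1}$ and
$j\geq2$, put
\[
\mu_j(x)=\sum_{0<a<p^j,\ p\nmid a}
[\eps]^{\ell(a)}\varphi^{j-\nu}(\sigma_a^{-1}x_{a,j}).
\]

\begin{proposition}[Colmez]\label{mu}
The sequence $\mu_j(x)$ converges weakly to an element $\mu(x)$. The map $\mu$
is functorial in $V$ and induces an isomorphism
$\calE\otimes_\Lambda\HH^1(\Qp,V)\cong\D(V)$.
\end{proposition}
\begin{proof}
Write $D=\D(V)$. To a local diffeomorphism $f:U\to U'$ of compact open subsets
of $\Qp$, Colmez \cite[\S V.1]{Co10} attaches a continuous map
$f_*:D\boxtimes U\to D\boxtimes U'$. It satisfies $(g\circ f)_*=g_*f_*$, and it
equals $[\eps]^b\sigma_a$ when $f(y)=ay+b$ with $a\in\Zp^\times$, $b\in\Zp$.
Here $D\boxtimes\Zp=D$ and $D\boxtimes\Zp^\times=D^{\psi=0}$. The $\mu_j(x)$
are the Riemann sums defining $\ell_*((1-\varphi)x)$.

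It follows that $\ell_*\sigma_a=[\eps]^{\ell(a)}\ell_*$. Since $\ell$ restricts
to a diffeomorphism $1+p^\nu\Zp\to\Zp$, it also follows that $\ell_*$
identifies the $\triangle$-coinvariants of $D^{\psi=0}$ with $D$. Finally, by
\cite[\S VI.1]{Co10}, the map $1-\varphi:D^{\psi=1}\to D^{\psi=0}$ becomes an
isomorphism after extending scalars in the source from the Iwasawa algebra to
$\calE(\Gamma)$. Taking $\triangle$-coinvariants gives the result.
\end{proof}

We need to know how fast the sequence converges.

\begin{lemma}\label{rate}
Let $x\in\D(T)^{\psi=1}$ and $m,k\geq1$. Then
$\mu(x)-\mu_j(x)\in U_{m,kp^{j-\nu}}$ for all large $j$.
\end{lemma}
\begin{proof}
Write $a'=a+sp^j$ with $0\leq s<p$. By \eqref{decomp} we have
$x_{a,j}=\sum_s[\eps]^s\varphi(x_{a',j+1})$. Also
\[
\ell(a')=\ell(a)+p^{j-\nu}s/a+p^{j+1-\nu}u,\qquad u=u(a,s)\in p^{j-2}\Zp .
\]
Therefore
\[
\mu_{j+1}(x)-\mu_j(x)=\sum_{a,s}[\eps]^{\ell(a)+p^{j-\nu}s/a}\,
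\varphi^{j+1-\nu}\Big(\big([\eps]^u\sigma_{a/a'}-1\big)\sigma_a^{-1}x_{a',j+1}\Big).
\]
The elements $\sigma_a^{-1}x_{a',j+1}$ lie in the compact set $D^\sharp$, on
which $\Zp\rtimes\Gamma$ acts continuously. As $j\to\infty$, we have $u\to0$ and
$a/a'\to1$ uniformly. So for large $j$, the argument of $\varphi^{j+1-\nu}$ lies
in $U_{m,k}$ for all $a$ and $s$. Thus
$\mu_{j+1}(x)-\mu_j(x)\in U_{m,kp^{j-\nu}}$. These subgroups are closed and
decrease with $j$, so we conclude by summing.
\end{proof}

\subsection{Evaluation at the boundary}

Give $\calS$ the norm $\limsup|\cdot|$, for which it is complete. If $z\in\at$
is overconvergent, then $\theta_n(z)$ is defined for large $n$. By (2) and (4),
the element $\Theta(z)=(\theta_n(z))_n$ of $\calS$ has norm at most $1$. The
overconvergent elements form a $p$-adically dense subring of $\at$, and if $pz$
is overconvergent then so is $z$. Hence $\Theta$ extends by $p$-adic continuity
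to a $G_{\Qp}$-equivariant ring homomorphism
\[
\Theta:\bt\to\calS
\]
which does not increase norms. We also write $\Theta$ for the induced map
$\bt\otimes_{\Qp}V\to\calS\otimes_LV$.

\begin{lemma}\label{limit}
Let $z$ and $z_n$ be elements of $\at\otimes T$. Suppose that $w_n(z_n)$ is
bounded below, and that for each $m$ we have $z_n-z\in U_{m,mp^n}$ for all large
$n$. Then $\Theta(z)=(\theta_n(z_n))_n$.
\end{lemma}
\begin{proof}
Choose $A\geq1$ with $w_n(z_n)\geq-A$. Fix $m$, and choose an overconvergent
$z'$ congruent to $z$ modulo $p^m$. For large $n$ we can write
\[
z_n-z'=y_n+y_n',\qquad y_n\in[\varpi]^{mp^n}\at^+\otimes T,\quad
y_n'\in p^m\at\otimes T.
\]
By (2), $w_n(z')\geq-A$ for large $n$, and so $w_n(y_n')\geq-A$. Now (4) gives
$v_p(\theta_n(y_n'))\geq m/2-A$, while $v_p(\theta_n(y_n))\geq m$. Since
$\Theta(z)-\Theta(z')$ has norm at most $p^{-m}$, the difference
$\Theta(z)-(\theta_n(z_n))_n$ has norm at most $p^{A-m/2}$. Let $m\to\infty$.
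\end{proof}

\subsection{The dual exponential at ramified characters}

Suppose $V$ is de Rham, and put $N=n+\nu$. Define an $L$-linear map
$S_n:K_N\otimes_{\Qp}L\to\Cp$ and a Gauss sum by
\[
S_n(y)=\sum_{b\in(\ZZ/p^N)^\times}\chi_n(b)^{-1}\sigma_b(y)\quad(y\in K_N),
\qquad\mathfrak{g}_n=S_n(\eps^{(N)}).
\]
Since $\chi_n$ is primitive of conductor $p^N$ and has values in $\mu_{p^n}$,
we have $\mathfrak{g}_n\sigma_{-1}(\mathfrak{g}_n)=p^N$. Hence
$v_p(\mathfrak{g}_n)=N/2$.

For $x\in\D(V)^{\psi=1}$, write $\exp^*(x_N)=\sum_{h_i\geq0}\exp^*(x_N)_ie_i$,
and put
\[
E_n(x)=\mathfrak{g}_n^{-1}\sum_{h_i\geq0}h_i!\,p^{N(h_i+1)}
S_n\big(\exp^*(x_N)_i\big)f_i\ \in(\Cp\otimes_LV)/\F .
\]
The map $S_n$ identifies the $\chi_n$-part of $K_N\otimes_{\Qp}\Cp$ with $\Cp$.
So $E_n$ is the composite of specialization at $\chi_n$ with a linear map on
$H^1(\Qp,V_{\chi_n})$ whose kernel is $H^1_g$.

\begin{lemma}\label{gauss}
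Suppose $c\geq1$ and $N\geq2c+1$. Let $y\in K_c$ and $a\in\ZZ$. Then
$S_n((\eps^{(N)})^ay)$ is zero if $p\mid a$, and equals
$\mathfrak{g}_n\chi_n(a)\sigma_a^{-1}(y)$ otherwise.
\end{lemma}
\begin{proof}
We have $\chi_n(b)=(\eps^{(N)})^{\log b}$. Replacing $b$ by $b(1+p^{N-c}s)$
multiplies the term $\chi_n(b)^{-1}(\eps^{(N)})^{ab}\sigma_b(y)$ by
$(\eps^{(c)})^{s(ab-1)}$. Averaging over $s$, we may restrict the sum to those
$b$ with $ab\equiv1\pmod{p^c}$. There are none if $p\mid a$. Otherwise
$\sigma_b(y)=\sigma_a^{-1}(y)$ for all of them, and the sum is
$\sigma_a^{-1}(y)S_n((\eps^{(N)})^a)=\sigma_a^{-1}(y)\chi_n(a)\mathfrak{g}_n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
We may assume $x\in\D(T)^{\psi=1}$. Fix $c$ as in Lemma \ref{sharpmod}, let $n$
be large, and put $j=N-c$. By \eqref{decomp},
\[
\iota_N(x)=\sum_{0\leq a<p^j}(\eps^{(N)})^ae^{at/p^N}\iota_c(x_{a,j}).
\]
Fix $i$ with $h=h_i\geq0$. Theorem \ref{CC} gives
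\[
p^N\exp^*(x_N)_i=\sum_a(\eps^{(N)})^a\sum_{k=0}^h
\frac{(a/p^N)^{h-k}}{(h-k)!}\,x_{a,j}^{(i,k)} .
\]
All the $x_{a,j}$ lie in $D^\sharp$, so the coefficients $x_{a,j}^{(i,k)}$ are
bounded independently of $a$ and $n$. Hence
\[
h!\,p^{N(h+1)}\exp^*(x_N)_i=\sum_a(\eps^{(N)})^aa^hx_{a,j}^{(i,0)}+O(p^N),
\]
where $O(p^s)$ denotes a term of valuation at least $s$ minus a constant
independent of $n$. Apply $S_n$ and divide by $\mathfrak{g}_n$. By Lemma
\ref{gauss}, the $f_i$-coordinate of $E_n(x)$ is
\[
\sum_{p\nmid a}\chi_n(a)\,a^h\sigma_a^{-1}\big(x_{a,j}^{(i,0)}\big)+O(p^{N/2}).
\]
Since $\sigma_a^{-1}(t^{-h})=a^ht^{-h}$, the element $a^h\sigma_a^{-1}(z^{(i,0)})$
is the $f_i$-coordinate of $\theta_c(\sigma_a^{-1}z)$. Moreover
$\theta_n([\eps]^{\ell(a)})=\chi_n(a)$ and $\theta_n\varphi^{j-\nu}=\theta_c$.
We conclude that
\[
E_n(x)=\theta_n(\mu_j(x))+O(p^{N/2})\quad\bmod\F .
\]

It remains to apply Lemma \ref{limit} with $z=\mu(x)$ and $z_n=\mu_j(x)$. Its
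first hypothesis holds because $w_n(\mu_j(x))\geq\inf_{D^\sharp}w_c$. Its second
hypothesis is Lemma \ref{rate} with $k=mp^c$, because $j-\nu=n-c$.
\end{proof}

\section{General position}

\subsection{The action of local monodromy}

Fix a nonprincipal ultrafilter $\U$ on $\mathbb{N}$. Let $\Omega$ be the
quotient of $\calS$ by the ideal of sequences with $\lim_\U|y_n|=0$. It is a
complete valued field, and it contains $\Cp$ as the constant sequences. It is
algebraically closed, since monic polynomials of fixed degree with bounded
coefficients have bounded roots. The group $G_{\Qp}$ acts on $\Omega$ termwise.
The map $\Theta:\bt\to\Omega$ is an equivariant homomorphism of fields which
does not increase norms, so it is an isometry.

Put $\breve{\QQ}_p=W(\overline{\mathbb{F}}_p)[1/p]$. For
$\xi\in\overline{\mathbb{F}}_p$, the sequence $\theta_n([\xi])=[\xi^{p^{-n}}]$
is periodic. Hence $\Theta$ maps $\breve{\QQ}_p\subset\bt$ onto
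$\breve{\QQ}_p\subset\Cp$.

\begin{lemma}\label{disjoint}
The subfields $\Theta(\bt)$ and $\Cp$ of $\Omega$ are linearly disjoint over
$\breve{\QQ}_p$.
\end{lemma}
\begin{proof}
The field $\Theta(\bt)$ is discretely valued with uniformizer $p$. So any finite
dimensional $\breve{\QQ}_p$-subspace of it has a basis of integral elements
$b_s$ whose reductions are linearly independent over $\overline{\mathbb{F}}_p$.
Suppose $\sum y_sb_s=0$ with $y_s\in\Cp$ and $\max|y_s|=1$. The residue field of
$\Cp$ is $\overline{\mathbb{F}}_p$, so reducing this relation gives a
contradiction.
\end{proof}

Let $\rho:G_{\Qp}\to\GL(V)$ be a de Rham representation. Let $G^{\mathrm{der}}$
be the derived group of the Zariski closure of its image, and put
$\F_\Omega=\Omega\otimes_{\Cp}\F$. Given $x_1,\dots,x_r\in\HH^1(\Qp,V)$, define
linear maps
\[
u_n:\Cp^r\to H^1(\Qp,V_{\chi_n}),\qquad u:\Omega^r\to\Omega\otimes_LV
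\]
by sending the $s$-th basis vector to the specialization of $x_s$ and to
$\Theta(\mu(x_s))$ respectively.

\begin{theorem}\label{position}
For all $n$ in some member of $\U$, we have
\[
\dim u_n^{-1}(H^1_g)\leq
\min_{g\in G^{\mathrm{der}}(\Omega)}\dim u^{-1}(g\F_\Omega).
\]
\end{theorem}
\begin{proof}
By Theorem \ref{A}, the matrix of $u$ modulo $\F_\Omega$ is the class of the
sequence of matrices $(E_n(x_s))_s$. A minor which is nonzero in $\Omega$ is
nonzero for all $n$ in a member of $\U$. For these $n$ we get
\[
\dim u_n^{-1}(H^1_g)\leq\dim u^{-1}(\F_\Omega).
\]

Let $I=\Gal(\overline{\QQ}_p/\Qp^{\mathrm{ab}})$ and $\gamma\in I$. Then
$\gamma$ lies in $H$ and acts trivially on $\breve{\QQ}_p\subset\bt$. By Lemma
\ref{disjoint}, the compositum $\Omega_0=\Theta(\bt)\Cp$ has an automorphism
$\gamma^*$ which fixes $\Cp$ pointwise and satisfies
$\gamma^*\Theta=\Theta\gamma$. Both $u$ and $\F_\Omega$ are defined over
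$\Omega_0$. The semilinear automorphism $\gamma^*\otimes\rho(\gamma)$ of
$\Omega_0\otimes_LV$ fixes each $\Theta(\mu(x_s))$, because $\mu(x_s)$ is
$H$-invariant. It carries $\F$ to $\rho(\gamma)\F$. Therefore
\[
\dim u^{-1}(\rho(\gamma)\F_\Omega)=\dim u^{-1}(\F_\Omega)\qquad(\gamma\in I).
\]
The set of $g$ with $\dim u^{-1}(g\F_\Omega)\geq\dim u^{-1}(\F_\Omega)$ is
Zariski closed and contains $\rho(I)$. As $I$ contains the commutator subgroup of
$G_{\Qp}$, this set contains $G^{\mathrm{der}}(\Omega)$.
\end{proof}

\begin{remark}\label{conj}
It is enough to treat the standard characters. Indeed, any character of
$\Gamma/\triangle$ of order $p^n$ is carried to $\chi_n$ by an element of
$G_{\Qp}$. This changes the embedding of $L$ in $\Cp$ but no dimensions, and
there are only finitely many embeddings. So if a bound on dimensions fails for
infinitely many characters of finite order, then for some embedding it fails for
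infinitely many $\chi_n$. We can then choose $\U$ to contain the set of these
$n$.
\end{remark}

The case $r=1$ already sharpens the theorem on universal norms
\cite{PR00, Be05} for the following representations.

\begin{corollary}\label{norms}
Suppose $V$ is absolutely irreducible on every open subgroup of $G_{\Qp}$ and
has a Hodge-Tate weight $\leq0$. Then a non-torsion class in $\HH^1(\Qp,V)$
specializes into $H^1_g$ at only finitely many characters of finite order.
\end{corollary}
\begin{proof}
Let $x$ be a counterexample. By Remark \ref{conj} and Theorem \ref{position},
for suitable choices $\Theta(\mu(x))$ lies in $g\F_\Omega$ for every
$g\in G^{\mathrm{der}}(\Omega)$. This vector is nonzero by Proposition \ref{mu}.
But $G^{\mathrm{der}}$ acts irreducibly and $\F$ is a proper subspace, so
$\bigcap_gg\F_\Omega=0$.
\end{proof}

\begin{remark}\label{sharp}
Irreducibility under $G_{\Qp}$ alone does not suffice. If $p$ is odd and $V$
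comes from an elliptic curve with good reduction and $a_p=0$, the kernels of
Kobayashi's Coleman maps \cite{Ko03} contain non-torsion classes which
specialize into $H^1_f$ at every other $\chi_n$. This agrees with Theorem
\ref{position}: here $G^{\mathrm{der}}$ is a torus and $\F$ is one of its
eigenlines.
\end{remark}

\subsection{Generic translates}

We now compute the minimum in Theorem \ref{position} for a product of copies of
$\SL_2$. All vector spaces in this section are finite dimensional over $\Omega$.

\begin{lemma}\label{one}
Let $P$ and $Q$ be subspaces of an irreducible representation $M$ of $\SL_2$.
Then $\dim(gP\cap Q)=\max(0,\dim P+\dim Q-\dim M)$ for some $g\in\SL_2$.
\end{lemma}
\begin{proof}
The pairs of the given dimensions for which this fails form a closed subset of a
product of Grassmannians, stable under $\SL_2\times\SL_2$. Suppose it is not
empty. By Borel's fixed point theorem it contains a pair in which $P$ is stable
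under the upper triangular matrices and $Q$ under the lower triangular ones.
Then $P$ is spanned by the weight vectors of highest weights and $Q$ by those of
lowest weights. So the equality holds with $g=1$, a contradiction.
\end{proof}

The next lemma is a variant of Rado's theorem on independent transversals. Let
$M=\bigoplus M_\tau$ be a finite sum of irreducible representations of $\SL_2$,
and let $P_\tau\subset M_\tau$ have codimension $c_\tau$. For a set $J$ of
indices, put $M_J=\bigoplus_{\tau\in J}M_\tau$ and $c_J=\sum_{\tau\in J}c_\tau$.

\begin{lemma}\label{rado}
For any linear map $u:Z\to M$, we have
\[
\min_{(g_\tau)\in\prod\SL_2}\dim u^{-1}\Big(\bigoplus g_\tau P_\tau\Big)
=\max_J\big(\dim u^{-1}(M_J)-c_J\big).
\]
Moreover, there is a largest set $J$ attaining the maximum.
\end{lemma}
\begin{proof}
The inequality $\geq$ is clear. For the converse we induct on the number of
summands, the case of none being trivial. Write $u=(u_1,u')$, where $u_1$ is the
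first component. The minimum is attained on a dense open set. So we can choose
$(g_\tau)_{\tau\neq1}$ attaining it both for $u'$ and for the restriction of
$u'$ to $\ker u_1$. Put $Z'=u'^{-1}(\bigoplus_{\tau\neq1}g_\tau P_\tau)$, and
choose $g_1$ by Lemma \ref{one} applied to $P_1$ and $u_1(Z')$. Then
\[
\dim u^{-1}\Big(\bigoplus g_\tau P_\tau\Big)
=\max\big(\dim(Z'\cap\ker u_1),\ \dim Z'-c_1\big).
\]
By induction, the first term is the maximum over the sets $J$ not containing
$1$, and the second is the maximum over those containing $1$.

Finally, the function $\phi(J)=\dim u^{-1}(M_J)-c_J$ satisfies
$\phi(J\cup J')+\phi(J\cap J')\geq\phi(J)+\phi(J')$. So a union of two sets
attaining the maximum also attains it.
\end{proof}

\section{Main Theorems}

\subsection{The rank formula}

We return to the global notation of the introduction.

\begin{proof}[Proof of Theorem \ref{B}]
Let $s$ be the maximum in the statement. We work with $V_\chi$. Let
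$Z_\Sigma(\chi)\subset H^1(G_{F,S},V_\chi)$ be defined by the same local
conditions as $Z_\Sigma$, and let $P$ be the set of all places above $p$. By
\S\ref{iw}, after discarding finitely many $\chi$ we may assume:
\begin{enumerate}
\item[(i)] $Z_\Sigma\otimes_{\Lambda,\chi}\Cp\cong Z_\Sigma(\chi)$, of dimension
$s_\Sigma$, for every $\Sigma$;
\item[(ii)] at every finite $v\in S$, the groups $H^0$ and $H^2$ vanish for all
subquotients of $V_\chi|_{G_{F_v}}$.
\end{enumerate}
Then there is no local condition at the places of $S$ away from $p$. At
$v\mid p$, the functor $H^1$ is exact on subquotients of $V_\chi$. From
\eqref{dimf} and the assumptions on the weights, we get
\[
H^1(F_v,V^+_{v,\chi})=H^1_f(F_v,V^+_{v,\chi})\subset
H^1_f(F_v,V^{++}_{v,\chi})=H^1_f(F_v,V_\chi),
\]
and the last space has codimension $c_v$ in $H^1(F_v,V^{++}_{v,\chi})$.

It follows that $H^1_f(F,V_\chi)$ meets $Z_\Sigma(\chi)$ in a subspace of
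codimension at most $\sum_{v\in\Sigma}c_v$. This proves
$\dim H^1_f(F,V_\chi)\geq s$. It also follows that $H^1_f(F,V_\chi)$ is
contained in $Z_P(\chi)$, and that localization sends it into
\[
\bigoplus_{v\mid p}H^1_f(F_v,M_{v,\chi})=H^1_f(\Qp,M_\chi).
\]

Suppose $\dim H^1_f(F,V_\chi)>s$ for infinitely many $\chi$. The hypotheses do
not depend on the embedding of $L$. So by Remark \ref{conj} we may assume that
this holds for $\chi_n$, for all $n$ in a member of $\U$. Choose elements of
$Z_P$ which form a basis modulo torsion, and let
$x_1,\dots,x_r\in\HH^1(\Qp,M)$ be their localizations. We apply Theorem
\ref{position} to $M$ and these classes.

The Hodge-Tate decomposition does not change on restriction to an open subgroup,
so $\F=\bigoplus\F_\tau$ with $\F_\tau\subset\Cp\otimes_LM_\tau$. Let $c_\tau$
be the codimension of $\F_\tau$; the sum of the $c_\tau$ over the embeddings
inducing $v$ is $c_v$. We discard the indices with $M_\tau=0$. Since $\SL_2$ is
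perfect, the groups in (L1) lie in $G^{\mathrm{der}}$. By Theorem \ref{position}
and Lemma \ref{rado}, for all $n$ in a member of $\U$,
\[
\dim H^1_f(F,V_{\chi_n})\leq\dim u_n^{-1}(H^1_g)\leq\max_J\phi(J),
\qquad\phi(J)=\dim u^{-1}(\Omega\otimes_LM_J)-c_J .
\]
Here $J$ runs over sets of embeddings, and we must replace it by a set of
places.

The group $H_L=\Gal(\overline{\QQ}_p/L(\mu_{p^\infty}))$ acts semilinearly on
$\Omega\otimes_LM$, through its termwise action on $\Omega$. This action fixes
each $\Theta(\mu(x_i))$, preserves $\F_\Omega$, and permutes the summands
$\Omega\otimes_LM_\tau$. So $\phi$ is $H_L$-invariant, and so is the largest set
$J$ on which $\phi$ is maximal. By (L2), the group $H_L$ is transitive on the
embeddings inducing a given place $v$ with $M_v\neq0$. Hence $J$ consists of all
the embeddings inducing the places of some set $\Sigma$.

By Proposition \ref{mu}, applied to each $\Ind M_v$, the map $u$ is the base
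change of
\[
Z_P\to\bigoplus_{v\mid p}\HH^1(F_v,M_v)
\]
along the injection $\Lambda\subset\calE\to\Omega$. The kernel of the projection
of this map to the places outside $\Sigma$ has rank $s_\Sigma$. Therefore
$\phi(J)=s_\Sigma-\sum_{v\in\Sigma}c_v\leq s$, a contradiction.
\end{proof}

As in the ordinary case, the bottom layer bounds the whole tower. Let
$H^1_g(F,V)$ be the space of classes which are unramified outside $p$ and lie in
$H^1_g$ above $p$.

\begin{lemma}\label{special}
Suppose $H^0(F_v,V/V_v^+)=H^0(F_v,V/V_v^{++})=0$ for all $v\mid p$. Then the
image of $Z_\Sigma$ in $H^1(G_{F,S},V)$ has dimension at least $s_\Sigma$, and
consists of classes unramified outside $p$.
\end{lemma}
\begin{proof}
Let $\gamma$ be a topological generator of $\Gamma/\triangle$. By hypothesis,
the local modules in the definition of $Z_\Sigma$ have no
$(\gamma-1)$-torsion. So $Z_\Sigma/(\gamma-1)$ injects into
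$\HH^1(G_{F,S},V)/(\gamma-1)$, and hence into $H^1(G_{F,S},V)$. For a finite
place $v\nmid p$ with inertia group $I_v$, Frobenius has no invariants on
$H^1(I_v,V)\otimes_L\Lambda$, since its image in $\Gamma/\triangle$ has infinite
order. So every Iwasawa class is unramified at $v$.
\end{proof}

\begin{corollary}
Under the hypotheses of Theorem \ref{B} and Lemma \ref{special}, we have
$\dim H^1_f(F,V\otimes\chi)\leq\dim H^1_g(F,V)$ for almost all $\chi$. In
particular, if $H^1_g(F,V)=0$, then $\dim H^1_f(F',V)$ is bounded as $F'$ runs
over the finite layers of $F\QQ_\infty/F$.
\end{corollary}
\begin{proof}
On the image of $Z_\Sigma$, the map $\exp^*$ at $v$ vanishes if $v\notin\Sigma$.
If $v\in\Sigma$ it takes values in $\Fil^0\DdR(V_v^{++})$, which has dimension
$c_v$. So $\dim H^1_g(F,V)\geq s_\Sigma-\sum_{v\in\Sigma}c_v$ for every
$\Sigma$.
\end{proof}

\subsection{Selmer groups of minimal dimension}

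In this section $F=\QQ$, and we take $V_p^+=0$ and $V_p^{++}=V$. Put
$\delta(V)=\rank_\Lambda\HH^2(G_{\QQ,S},V)$. This number does not depend on $S$,
and does not change when $V$ is twisted by a continuous character of
$\Gamma/\triangle$. The weak Leopoldt conjecture for $V$ over
$\QQ(\mu_{p^\infty})$ says that $\delta(V\otimes\eta)=0$ for every character
$\eta$ of $\triangle$. Poitou-Tate duality and the global Euler characteristic
formula give
\begin{equation}\label{ranks}
s_\emptyset=\delta(V^\vee(1)),\qquad s_{\{p\}}=d^-(V)+\delta(V).
\end{equation}
We first check that (b) and (c) of Theorem \ref{C} imply (a). The first of these
implications is an argument of Coates and Sujatha \cite{CS05}.

\begin{lemma}\label{abelian}
If the semisimplified reduction of $V$ has abelian image, then $\delta(V)=0$.
\end{lemma}
\begin{proof}
Choose an abelian number field $F'$ containing $\mu_{2p}$ over which this
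reduction is trivial, and enlarge $S$ so that $F'$ is unramified outside it. By
the theorem of Ferrero and Washington \cite{FW79}, the integral Iwasawa $H^2$ of
the trivial module $\mathbb{F}_p$ over $F'$ is finite. The functor $H^2$ is
right exact for $G_{F',S}$. By d\'evissage and Nakayama's lemma, the Iwasawa
$H^2$ of $T$ over $F'$ is finitely generated over $\OO$. Finally, corestriction
to $\QQ$ is surjective after inverting $p$.
\end{proof}

\begin{lemma}\label{even}
Let $f$ be a newform of weight $\geq2$ such that the Zariski closure of the
image of $G_{\Qp}$ on $V_f$ contains $\SL_2$. For $j\geq1$, put
$W_j=\Sym^{2j}V_f\otimes(\det V_f)^{-j}$. Then $\delta(W_j\otimes\eta)=0$ for
every Dirichlet character $\eta$.
\end{lemma}
\begin{proof}
We use two theorems of Newton and Thorne. First, $\Sym^jf$ is a cuspidal
automorphic representation, since $f$ does not have complex multiplication
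\cite{NT21}. Second, let $r$ be attached to a regular algebraic conjugate
self-dual cuspidal representation over a CM field $E$, and suppose the image of
$G_{E(\mu_{p^\infty})}$ is enormous. Then $H^1_f(E^+,\mathrm{ad}\,r)=0$
\cite[Theorem A]{NT23}. The image is enormous if its Zariski closure contains an
irreducible $\SL_2$ \cite[\S2]{NT23}.

Suppose first that $\eta(-1)=(-1)^{j+1}$, and put $U=W_j\otimes\eta$. Let $E$ be
an imaginary cyclotomic field over which $\eta$ is trivial. Let $r$ be a
conjugate self-dual twist of $\Sym^jV_f|_{G_E}$ by an algebraic Hecke character.
Complex conjugation acts on $\mathrm{ad}\,r$ by its action on
$\mathrm{End}(\Sym^jV_f)$, followed by $X\mapsto-X^*$, where $X^*$ is the
adjoint for the invariant bilinear form. This involution is $(-1)^{j+1}$ on the
summand $W_j$. So $U|_{G_{E^+}}$ is a summand of $\mathrm{ad}\,r$, and
$H^1_f(\QQ,U)=0$.

The representation $U$ has $j$ positive Hodge-Tate weights, and complex
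conjugation fixes a subspace of dimension $j$. By Poitou-Tate duality,
$H^1_f(\QQ,U^\vee(1))=0$ as well. Neither $U$ nor $U^\vee(1)$ has
$G_{\Qp}$-invariants. Lemma \ref{special} with $\Sigma=\emptyset$ and
\eqref{ranks} now give $\delta(U)=\delta(U^\vee(1))=0$.

If $\eta$ has the other parity, let $\omega:\Gamma\to\triangle$ be the
projection with kernel $1+p^\nu\Zp$, and apply the above to
$U=W_j\otimes\eta^{-1}\omega$. Then $U^\vee(1)$ is the twist of
$W_j\otimes\eta$ by a character of $\Gamma/\triangle$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
By Lemmas \ref{abelian} and \ref{even}, applied to the twists of $V$ and
$V^\vee(1)$, we may assume (a). For each fixed $k$, the claim follows from
\eqref{ranks} and Theorem \ref{B}, applied to the twists of $V(k)$ by the
characters of $\triangle$.

It remains to treat all large $|k|$ at once. Distinct pairs $(k,\chi)$ give
distinct characters of $\Gamma$, so the statements of \S\ref{iw} hold for almost
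all pairs. If the weights of $W$ are all $\geq1$, then by \eqref{dimf} there is
no local condition, and $H^1_f(\QQ,W)$ has dimension $s_{\{p\}}=d^-(W)$. If they
are all $\leq0$, then $H^1_f(\Qp,W)=0$, and the dimension is $s_\emptyset=0$.
Both agree with the formula.
\end{proof}

The local hypothesis is easy to check for modular forms.

\begin{lemma}\label{check}
Let $f$ be a newform of weight $\geq2$ and level prime to $p$, with Hecke roots
$\alpha,\beta$ at $p$. Suppose that neither is a $p$-adic unit and that
$\alpha/\beta$ is not a root of unity. Then the Zariski closure of the image of
$G_{\Qp}$ on $V_f$ contains $\SL_2$.
\end{lemma}
\begin{proof}
By weak admissibility, $V_f|_{G_{\Qp}}$ is absolutely irreducible and its Hodge
line is not $\varphi$-stable. If the lemma fails, then after enlarging $L$ the
representation becomes a sum of two characters over a finite extension, of
residue degree $m$ say. Its Hodge line is then $\varphi^m$-stable. But
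$\alpha^m\neq\beta^m$, so $\varphi$ and $\varphi^m$ have the same eigenlines.
\end{proof}

\begin{corollary}
Let $f$ be Ramanujan's cusp form of weight $12$, and let $p\in\{2,3,5,7\}$. The
conclusion of Theorem \ref{C} holds for $\Sym^mV_f$ for every $m\geq1$. If $m$
is odd and $W$ is the Tate twist of $\Sym^mV_f$ with $W\cong W^\vee(1)$, then
$\dim H^1_f(\QQ(\mu_{p^n}),W)$ is bounded as $n\to\infty$.
\end{corollary}
\begin{proof}
The reduction of $V_f$ is reducible at these primes \cite{SD73}, so (b) holds.
The coefficients $a_p=-24,\ 252,\ 4830,\ -16744$ have $p$-adic valuations
$3,2,1,1$. These lie strictly between $0$ and $11/2$, so $\alpha$ and $\beta$
have distinct positive valuations and Lemma \ref{check} applies. For the last
statement, note that $d^-$ and $\dim\Fil^0\DdR$ both equal $(m+1)/2$ for every
twist of $W$ by a character of finite order.
\end{proof}

\end{document}
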